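# Non-uniqueness of Leray–Hopf solutions of the unforced Hall-MHD equations in 2½ and 3 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the viscous, resistive 2½-dimensional Hall-MHD system is not well posed in the energy class. There is a bounded, compactly supported magnetic field, smooth except at one point, which together with zero velocity generates a continuum of global solutions. All of them are smooth for $t>0$ and satisfy the energy equality. There is no external force. In dimensions $d=2$ and $d=3$, the magnetic fields that produce non-uniqueness are dense in $H^s$ for every $0\le s<d/2$. The proof constructs a linearly unstable, discretely self-similar solution, without computer assistance.

## 1. Introduction

Let $d\in\{2,3\}$. We consider divergence-free fields $u,B:\mathbb R^d\times(0,\infty)\to\mathbb R^3$. When $d=2$ we set $\partial_3=0$; this is the 2½-dimensional case. Write $Q(B,C)=\nabla\times((\nabla\times B)\times C)$, and let $\mathbb P$ be the Leray projection. The Hall-MHD system is

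$$
\partial_tu+\mathbb P(u\cdot\nabla u-B\cdot\nabla B)=\nu\Delta u,\qquad
\partial_tB+Q(B,B)=\Delta B+\nabla\times(u\times B).\tag{1.1}
$$

The viscosity $\nu>0$ is arbitrary. Any positive resistivity and Hall coefficient can be scaled to 1. Dropping the fluid gives electron MHD,

$$
\partial_tB+Q(B,B)=\Delta B.\tag{1.2}
$$

A *Leray–Hopf solution* is a weak solution in $L^\infty_tL^2\cap L^2_t\dot H^1$ satisfying

$$
\|(u,B)(t)\|_{L^2}^2+2\int_{t_0}^t\big(\nu\|\nabla u\|_{L^2}^2+\|\nabla B\|_{L^2}^2\big)\le\|(u,B)(t_0)\|_{L^2}^2\tag{1.3}
$$

for $t_0=0$ and almost every $t_0>0$, and all $t\ge t_0$.

### Previous results

Without the Hall term, the planar problem is globally well posed in the energy class [ST]. Chae and Lee [CL] proved Serrin-type criteria and small-data global existence for (1.1), and pointed out that global well-posedness of the 2½-dimensional system is wide open. The state of knowledge is as follows.

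* Leray–Hopf solutions exist [CDL, CW]. For $d=2$, partially regular solutions exist [CW], and every Leray–Hopf solution is eventually smooth [JS]. Their uniqueness for $d=2$ is recorded as open in [JS].
* For data in $H^{d/2}$ the problem is locally well posed. For $d=2$ see [BK] and [JS, §2], and for $d=3$ see [Z]. Weak–strong uniqueness results are in [DT, JS].
* Dai [D1] constructed non-unique weak solutions in $L^\infty_tL^2\cap L^2_tH^1$ on $\mathbb T^3$ by convex integration. They are not known to satisfy (1.3); see [D2].
* Leray–Hopf non-uniqueness for the unforced three-dimensional Navier–Stokes equations was obtained in [HWY]; see also [CIJ, VC]. This applies to (1.1) with $d=3$, $B=0$ and an unbounded initial velocity. It says nothing about $d=2$ or about bounded data, because Navier–Stokes solutions are locally unique in those cases.

### Results

Call a solution *regular on $[0,T]$* if the following hold.

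1. It belongs to $C([0,T];H^s)$ for all $s<d/2$, and to $C^\infty((0,T];H^k)$ for all $k$.
2. Equality holds in (1.3) for all $0\le t_0\le t\le T$.
3. The fields $u,B$ are bounded, and $\|\nabla B(t)\|_{L^m}\le C_m\,t^{-\frac12(1-d/m)}$ for $d<m\le\infty$.

We use polar or cylindrical coordinates, with $r=(x_1^2+x_2^2)^{1/2}$. Fix an even function $\chi\in C_c^\infty(-1,1)$ equal to 1 on $[-\frac12,\frac12]$.

**Theorem 1.** *Let $d=2$. There are real trigonometric polynomials $p,q$ such that the data*

$$
u_0=0,\qquad B_0=\chi(r)\big(p(\log r)\,e_\theta+q(\log r)\,e_3\big)
$$

*generate a continuum of distinct global Leray–Hopf solutions of (1.1). Each is regular on $[0,T]$ for every $T<\infty$. One of them is $(0,e^{t\Delta}B_0)$.*

**Theorem 2.** *Let $d\in\{2,3\}$ and $0\le s<d/2$. Let $u_0\in\bigcap_kH^k$ be divergence free, for example $u_0=0$. The divergence-free fields in $H^s$ contain a dense set of $B_0$ with the following properties.*

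* *$B_0$ is compactly supported, and $|\nabla^kB_0(x)|\le C_k|x|^{-k}$ for all $k\ge0$ and $x\ne0$.*
* *There are $T>0$ and a continuum of global Leray–Hopf solutions with data $(u_0,B_0)$ that are regular and pairwise distinct on $[0,T]$.*

The same proofs give both theorems for (1.2).

The exponent $d/2$ is optimal, in view of local well-posedness in $H^{d/2}$. In three dimensions uniqueness therefore fails even for data in $H^1\cap L^\infty$. By property 3, our solutions satisfy the scale-invariant condition $\nabla B\in L^\gamma_tL^m_x$, $2/\gamma+d/m=1$, of [CL] with $L^\gamma$ replaced by weak $L^\gamma$.

Theorem 1 answers the 2½-dimensional well-posedness question negatively in the energy class. It does not decide whether *smooth* data can develop singularities.

### Method

We follow the principle of Jia and Šverák [JŠ] that an unstable scale-invariant solution produces non-uniqueness. The main task is to find such a solution without a force.

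Rotationally symmetric planar solutions of the heat equation solve (1.2) exactly. If we require only *discrete* self-similarity, Runge's theorem lets us prescribe the rotation rate of the electron fluid almost independently on two parts of each period. During a short first part, a strong in-plane field makes a disc move as an elastic body. A small perturbation displaces the disc together with the large field it carries, and so is amplified. During the second part, fast differential rotation switches off the Hall coupling, and the amplified perturbation diffuses to the next scale.

The second step is a form of relaxation enhancement [CKRZ]. Alternating amplification with free diffusion is familiar from dynamo theory [B]. The idea of carrying a planar instability into three dimensions through a slender geometry comes from [ABC].

## 2. Preliminaries

Set
$$\Lambda=e^{2\pi},\qquad I=[1,\Lambda^2],\qquad \mathcal Rh=h(\Lambda\,\cdot),\qquad \delta=\tfrac18 .$$
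An unmarked norm is the spatial $L^2$ norm. A field is *DSS* if $B(\Lambda x,\Lambda^2t)=B(x,t)$. Spaces are complexified when we discuss spectra.

### 2.1. Three facts about operators

On any Euclidean space, let $X$ be the space with norm $\|h\|_X=\|e^{|x|}h\|$. Hölder's inequality gives $\|\mathcal Rh\|_X\le\|h\|^{1-1/\Lambda}\|h\|_X^{1/\Lambda}$, and $X\cap H^1$ embeds compactly in $L^2$. This proves the first fact.

**(A)** If $U:X\to X\cap H^1$ is bounded, then $\mathcal RU$ is compact on $X$. If $U_n,U$ are uniformly bounded on $X$ and $\|U_n-U\|_{X\to L^2}\to0$, then $\mathcal RU_n\to\mathcal RU$ in operator norm on $X$.

A *discrete eigenvalue* is an isolated point of the spectrum whose Riesz projection has finite rank.

**(B)** If $K_n\to K$ in operator norm, every discrete eigenvalue of $K$ is a limit of discrete eigenvalues of $K_n$. Indeed, the Riesz projections converge in norm.

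**(C)** Suppose $\Gamma K'=K\Gamma$, where $K'$ is compact and $\Gamma$ is bounded with dense range. Then every discrete eigenvalue $\mu\ne0$ of $K$ is an eigenvalue of $K'$. Otherwise $\mu-K'$ would be onto, and the range of $\Gamma$ would lie in the range of $\mu-K$, a proper closed subspace.

### 2.2. Energy estimates

For a real field $\bar B$ with bounded spatial derivatives of all orders, define on divergence-free fields

$$
L^0_{\bar B}W=\Delta W-Q(W,\bar B),\qquad L_{\bar B}W=L^0_{\bar B}W-Q(\bar B,W).
$$

Thus $L_{\bar B}$ is the linearization of (1.2). The Hall cancellation

$$\operatorname{Re}\langle Q(W,\bar B),W\rangle=0$$

shows that the flow of $L^0_{\bar B}$ does not increase the $L^2$ norm. After differentiation, the same cancellation removes the top-order term. Hence, for either operator $L$, the problem $\partial_tW-LW=F$ is well posed on $J=[t_0,t_1]$, and

$$
\|W\|_{k,J}:=\|W\|_{C(J;H^k)}+\|W\|_{L^2(J;H^{k+1})}\le C\big(\|W(t_0)\|_{H^k}+\|F\|_{L^2(J;H^{k-1})}\big).\tag{2.1}
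$$

Here $k\ge 0$, and $C$ depends only on $k$, $|J|$ and $\|\bar B\|_{L^\infty_tW^{k+1,\infty}}$. Time cutoffs give the usual *smoothing estimate*: on $[t_0',t_1]$ with $t_0'>t_0$, the term $\|W(t_0)\|_{H^k}$ can be replaced by $\|W(t_0)\|$.

Let $\rho(x)>0$ satisfy $|\nabla\rho|\le\kappa\rho$ with $\kappa\le1$. Suppose $\partial_tW-L^0_{\bar B}W=F+\nabla\times E$. When we test with $\rho^2W$, the operator produces only the additional error $C\kappa\|\rho W\|\|\rho\nabla W\|$. Therefore

$$
\sup_I\|\rho W\|\le e^{C\kappa^2}\|\rho W(1)\|+C\|\rho(F,E)\|_{L^2(I;L^2)},\tag{2.2}
$$

where $C$ depends only on $\|\bar B\|_\infty$. The same computation shows that the flow of $L_{\bar B}$ maps $X$ into $L^\infty(I;X)$, with gradient in $L^2(I;X)$. These bounds depend only on $\|\bar B\|_{L^\infty_tW^{1,\infty}}$.

Since $H^3$ is an algebra,

$$
\|Q(W,W')\|_{L^2(I;H^2)}\le C\|W\|_{3,I}\|W'\|_{3,I}.\tag{2.3}
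$$

We also use the standard higher regularity for (1.1) and (1.2) [CDL, CL]. Let $V$ be a solution, or the difference between a solution and a smooth field whose derivatives are bounded and whose residual lies in every $H^k$. The Hall cancellation and the product inequality give

$$\tfrac{d}{dt}\|V\|_{H^k}^2+c\|\nabla V\|_{H^k}^2\le C_k(1+\|V\|^2_{W^{1,\infty}})(1+\|V\|_{H^k}^2).$$

So if $\|V\|_{3,J}<\infty$, then $V$ lies in every $H^k$ after the initial time of $J$.

### 2.3. Backgrounds

A *background* is a real DSS solution $\bar B=e^{t\Delta}\bar B_0+Z$ of (1.2) such that:

* $\bar B_0$ is divergence free, smooth away from $0$, and $\bar B_0(\Lambda x)=\bar B_0(x)$;
* $\langle x\rangle^\delta\nabla^kZ\in L^\infty(I;L^2)$ for all $k\ge0$.

For $t\in I$ it follows that

$$
|\nabla^ke^{t\Delta}\bar B_0|\le C_k\langle x\rangle^{-k}\quad(k\ge0),\qquad|\nabla^k\bar B|\le C_k\langle x\rangle^{-\delta}\quad(k\ge1).\tag{2.4}
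$$

The *Floquet operator* of a DSS field $\bar B$ is $\mathcal F=\mathcal RU$, where $U$ is the propagator of $L_{\bar B}$ from time $1$ to time $\Lambda^2$. It acts on divergence-free $L^2$ fields. A background is *unstable* if $\mathcal F$ has an eigenvalue $\mu$ with $|\mu|>1$.

**Lemma 3.** *For a background, the spectrum of $\mathcal F$ in $\{|\mu|>\Lambda^{-d/2}\}$ consists of discrete eigenvalues.*

*Proof.* Let $U^0$ be the propagator of $L^0_{\bar B}$. Then $\|\mathcal RU^0\|\le\Lambda^{-d/2}$. For solutions of $\partial_tW=L_{\bar B}W$, the map
$$W(1)\mapsto(\nabla\times\bar B)\times W\in L^2(I;L^2)$$
is compact, by the Aubin–Lions lemma and (2.4). By (2.1), $U-U^0$ is compact. The analytic Fredholm theorem gives the conclusion. ∎

## 3. An unstable planar background

**Proposition 4.** *For every $R>0$ there are real trigonometric polynomials $p,q$ such that*
$$\bar B=e^{t\Delta}\big(p(\log r)e_\theta+q(\log r)e_3\big)$$
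*is a background on $\mathbb R^2$ with a Floquet eigenvalue of modulus greater than $R$.*

### 3.1. Radial caloric functions

We identify functions of $r$ with radial functions of $y\in\mathbb R^4$. This is useful because

$$\Delta_{\mathbb R^2}(x_jf(r))=x_j\Delta_{\mathbb R^4}f.\tag{3.1}$$

For $a$ holomorphic near a compact time interval, put

$$
\mathcal E[a](r,t)=\sum_{j\ge0}\frac{a^{(j)}(t)\,r^{2j}}{4^j\,j!\,(j+1)!}.
$$

This is the unique solution of the heat equation on $\mathbb R^4$ that is entire in $r^2$ and equals $a(t)$ at $r=0$. By Cauchy's estimates, if $a$ is uniformly small on a fixed complex neighbourhood of the interval, then $\mathcal E[a]$ is small on bounded sets. Evaluating at $r=0$ gives

$$
e^{t\Delta}|y|^\alpha=c_\alpha\,\mathcal E[t^{\alpha/2}],\qquad c_\alpha=2^\alpha\Gamma(2+\alpha/2)\ne0,\qquad-2\le\operatorname{Re}\alpha\le-1.\tag{3.2}
$$

Define
$$w=\operatorname{Re}\mathcal E[t^{(-1+i)/2}],\qquad w_1=w(\cdot,1).$$
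Then $w_1(0)=1$. We claim that *the zeros of $w_1$ are simple and form a sequence $r_1<r_2<\dots\to\infty$.*

Indeed, $w_1=\operatorname{Re}h$, where $h''+(\frac3r+\frac r2)h'=\frac{-1+i}2h$. Hence

$$\big(r^3e^{r^2/4}\operatorname{Im}(\bar hh')\big)'=\tfrac12r^3e^{r^2/4}|h|^2 .$$

So $\operatorname{Im}(\bar hh')>0$ for $r>0$, which excludes double zeros of $\operatorname{Re}h$. By (3.2), $r^{1-i}h(r)$ has a nonzero limit at infinity, so there are arbitrarily large zeros.

Let $\mathcal D=\{|y|<r_1\}\subset\mathbb R^4$. Choose $r_*\in(0,r_1)$ so that

$$
\omega_1=(r_*^2-r^2)e^{-r^2/4}\qquad\text{satisfies}\qquad\int_{\mathcal D}\omega_1\,dy=0.\tag{3.3}
$$

Put $a_*(t)=(r_*^2-8)t^{-2}+8t^{-3}$ and $\omega=\mathcal E[a_*]$. This is a linear combination of the heat kernel and its time derivative, and $\omega(\cdot,1)=\omega_1$.

### 3.2. The reduced linear system

Write $B=\nabla^\perp\psi+be_3$, with $\nabla^\perp=(-\partial_2,\partial_1)$. Equation (1.2) becomes

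$$
\partial_t\psi+\nabla^\perp b\cdot\nabla\psi=\Delta\psi,\qquad\partial_tb+\nabla^\perp\psi\cdot\nabla\Delta\psi=\Delta b.
$$

The nonlinear terms vanish when $\psi$ and $b$ are radial.

Given $M\ge1$ and a polynomial $P(\zeta)=\sum_{n\ge1}P_n\zeta^n$, set

$$
\Omega=\operatorname{Re}\mathcal E\big[t^{-1}P(t^{i/2})\big],\tag{3.4}
$$

$$
p(\log r)=M\operatorname{Re}\frac{r^i}{c_{-1+i}},\qquad q(\log r)=\operatorname{Re}\sum_{n\ge1}\frac{P_n\,r^{in}}{in\,c_{-2+in}}.
$$

Since $\Lambda^i=1$, the field $\bar B$ in Proposition 4 is a background with $Z=0$. By (3.1) and (3.2), its potentials satisfy $\nabla\bar\psi=Mw\,x$ and $\nabla\bar b=\Omega\,x$. The linearized equations for $W=\nabla^\perp\phi+\beta e_3$ are therefore

$$
\partial_t\phi+\Omega\,\partial_\theta\phi-Mw\,\partial_\theta\beta=\Delta\phi,\qquad
\partial_t\beta+Mw\,\partial_\theta\Delta\phi-M(\Delta_{\mathbb R^4}w)\,\partial_\theta\phi=\Delta\beta.
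$$

Take $\phi=(x_1+ix_2)f$ and $\beta=(x_1+ix_2)\operatorname{div}G$, where $f$ is a radial function and $G$ is a radial vector field on $\mathbb R^4$. The linearized equations hold if, on $\mathbb R^4$,

$$
\begin{aligned}
\partial_tf&=\Delta f-i\Omega f+iMw\operatorname{div}G,\\
\partial_tG&=\Delta G-iM(w\nabla f-f\nabla w).
\end{aligned}\tag{3.5}
$$

For the rest of this section all spaces consist of radial objects on $\mathbb R^4$. Let $U_{M,\Omega}(t,t')$ be the propagator of (3.5), for any real radial $\Omega$ that is bounded with all its derivatives.

The term $-i\Omega f$ is skew, and the first-order part of (3.5) is symmetric hyperbolic. Thus, for $V=(f,G)$, $t\in I$ and $\rho\in\{1,e^{|y|}\}$,

$$
\frac d{dt}\|\rho V\|^2+\|\rho\nabla V\|^2\le CM\|\rho V\|^2,\qquad\textbf{with $C$ independent of $\Omega$.}\tag{3.6}
$$

Suppose $\Omega$ has the form (3.4), and $\mathcal RU_{M,\Omega}(\Lambda^2,1)$ has an eigenvalue $\mu\ne0$ on $X$. By parabolic smoothing, all derivatives of the eigenfunction lie in $X$. The associated $W$ is then in $L^2(\mathbb R^2)$ and satisfies $\mathcal FW=\mu W$. It is nonzero, because a smooth radial vector field with zero divergence vanishes.

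It therefore suffices to find such an eigenvalue with $|\mu|>R$. We do so by three successive limits.

### 3.3. Amplification without diffusion

Let $\mathcal I(s)$ be the group on $X$ generated by the symmetric hyperbolic system

$$
\partial_sf=-i\omega_1f+iw_1\operatorname{div}G,\qquad\partial_sG=-i(w_1\nabla f-f\nabla w_1).\tag{3.7}
$$

Put $\tau=\Lambda^2-1$ and $\pi(f,G)=(0,G)$. By (A), the operator

$$\mathcal K_\lambda=\mathcal R\,e^{\tau\Delta}\,\pi\,\mathcal I(\lambda)$$

is compact on $X$.

**Lemma 5.** *The spectral radius of $\mathcal K_\lambda$ tends to infinity as $\lambda\to\infty$.*

*Proof.* The symmetric hyperbolic system

$$
\partial_sv=-i\omega_1v+\operatorname{div}(w_1Y),\qquad\partial_sY=w_1\nabla v\tag{3.8}
$$

generates a unitary group $\mathcal V(s)$ on $L^2$. Let $\mathcal V_0(s)g$ be the first component of $\mathcal V(s)(g,0)$.

Let $(f,G)=\mathcal I(s)(0,G_0)$ with $G_0\in C_c^\infty$, and put $g=\operatorname{div}G$. Define $\xi$ by
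$$\partial_s\xi=-i\omega_1\xi+ig,\qquad \xi(0)=0.$$
Then $f=w_1\xi$ and $\partial_sG=-iw_1^2\nabla\xi$. It follows that $(v,Y)=-i(\partial_s\xi,w_1\nabla\xi)$ solves (3.8) with data $(g(0),0)$. Since $g=v+\omega_1\xi$, we obtain $g(\lambda)=\mathcal S_\lambda g(0)$, where

$$
\mathcal S_\lambda=\mathcal V_0(\lambda)+i\lambda\,\omega_1\mathcal A_\lambda,\qquad\mathcal A_\lambda=\frac1\lambda\int_0^\lambda\mathcal V_0(s)\,ds.
$$

Let $\Pi$ be the orthogonal projection onto the fixed vectors of $\mathcal V$, and let $\Pi_0g$ be the first component of $\Pi(g,0)$. By the mean ergodic theorem, both $\mathcal A_\lambda$ and $\mathcal A_\lambda^*$ converge strongly to $\Pi_0$.

We compute $\Pi_0$. Weak $L^2$ solutions of (3.8) are unique, so the fixed vectors are exactly the distributional $L^2$ solutions of

$$w_1\nabla v=0,\qquad\operatorname{div}(w_1Y)=i\omega_1v.$$

Thus $v$ is constant on $\mathcal D$ and on each annulus $A_j=\{r_j<r<r_{j+1}\}$. Test the second equation with cutoffs $\chi_\epsilon\to1_{A_j}$ that vary in layers of width $\epsilon$ along $\partial A_j$. The functions $w_1\nabla\chi_\epsilon$ are uniformly bounded and have shrinking supports, so they tend to $0$ in $L^2$. Hence $v|_{A_j}\int_{A_j}\omega_1=0$. Since $\omega_1<0$ on $A_j$, the function $v$ is a multiple of $1_{\mathcal D}$.

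Conversely, $v=1_{\mathcal D}$ occurs, with

$$Y=i\,1_{\mathcal D}\,\frac{y}{r^4w_1(r)}\int_0^r\omega_1(\varrho)\varrho^3\,d\varrho .$$

This field is bounded, by (3.3) and the simplicity of the zero $r_1$. Therefore
$$\Pi_0g=c_0\Big(\int_{\mathcal D}g\Big)1_{\mathcal D}\qquad\text{for some }c_0>0.$$

The operator $e^{\tau\Delta}\omega_1$ is compact on $L^2$. Consequently

$$\lambda^{-1}\mathcal Re^{\tau\Delta}\mathcal S_\lambda\longrightarrow i\,\mathcal Re^{\tau\Delta}\omega_1\Pi_0\qquad\text{in operator norm on }L^2.$$

The limit has rank one and trace $ic_0\Lambda^{-4}\int_{\mathcal D}\omega_1k$, where $k=e^{\tau\Delta}1_{\Lambda\mathcal D}$. The function $k$ is strictly decreasing in $r$. By (3.3),

$$\int_{\mathcal D}\omega_1k=\int_{\mathcal D}\omega_1\,\big(k-k(r_*)\big)>0.$$

By (B), for large $\lambda$ the operator $\mathcal Re^{\tau\Delta}\mathcal S_\lambda$ has a discrete eigenvalue of modulus at least $c\lambda$.

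Finally, $\mathcal K_\lambda$ is also compact on the space of pairs $(0,G)$ with $G,\nabla G\in X$. On this space
$$\operatorname{div}\circ\,\mathcal K_\lambda=\Lambda\mathcal Re^{\tau\Delta}\mathcal S_\lambda\circ\operatorname{div}.$$
The range of $\operatorname{div}$ contains all radial test functions of mean zero, so it is dense in radial $L^2$. Fact (C) finishes the proof. ∎

Fix $\lambda$ so that $\mathcal K_\lambda$ has an eigenvalue of modulus greater than $R$.

### 3.4. Restoring diffusion in a short window

For large $M$, put

$$t_M=1+\lambda/M,\qquad U_M=U_{M,M\omega}(t_M,1),\qquad\mathcal K_{\lambda,M}=\mathcal R\,e^{(\Lambda^2-t_M)\Delta}\,\pi\,U_M.$$

We claim that $\mathcal K_{\lambda,M}\to\mathcal K_\lambda$ in operator norm on $X$.

Let $V_M\rightharpoonup V$ in $X$ along a sequence $M\to\infty$. Consider the solutions of (3.5) with $\Omega=M\omega$ and data $V_M$, in the variable $s=M(t-1)\in[0,\lambda]$. By (3.6) they are uniformly bounded in $X$, and their $s$-derivatives are bounded in $H^{-2}$. Their diffusion coefficient is $1/M$, and the other coefficients converge uniformly to those of (3.7). Uniqueness for (3.7) gives $U_MV_M\rightharpoonup\mathcal I(\lambda)V$.

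The operators $\mathcal Re^{(\Lambda^2-t_M)\Delta}$ converge in norm to the compact operator $\mathcal Re^{\tau\Delta}$. Hence $(\mathcal K_{\lambda,M}-\mathcal K_\lambda)V_M\to0$ strongly, which proves the claim.

Using (B), fix $M$ so that $t_M<\Lambda^2$ and $\mathcal K_{\lambda,M}$ has a discrete eigenvalue of modulus greater than $R$.

### 3.5. Switching off the coupling

Let $I_0=[1,t_M]$ and, for large $n$, let $I_n=[t_M+\frac1n,\Lambda^2-\frac1n]$. The map $\zeta=t^{i/2}$ sends these intervals to two disjoint closed arcs of the unit circle. Thin closed annular sectors around the arcs have connected complement.

Apply Runge's theorem to the function equal to $M\zeta^{-1}t\,a_*(t)$ on the first sector and to $n\zeta^{-1}t\,a_*(t)$ on the second. Here $t=t(\zeta)$ is the corresponding local inverse. Multiplying the approximating polynomial by $\zeta$, we obtain $\Omega_n$ of the form (3.4) with

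$$
|\Omega_n-M\omega|\le\tfrac1n\ \text{ on }\{r\le n\}\times I_0,\qquad|\Omega_n-n\omega|\le\tfrac1n\ \text{ on }\{r\le n\}\times I_n.\tag{3.9}
$$

We have no useful bound on $\Omega_n$ elsewhere. Because of (3.6), none is needed.

**Lemma 6.** *As $n\to\infty$, in the norm of operators from $X$ to $L^2$,*

$$U_{M,\Omega_n}(t_M,1)\to U_M,\qquad U_{M,\Omega_n}(\Lambda^2,t_M)\to e^{(\Lambda^2-t_M)\Delta}\pi.$$

*Proof.* Let $V$ solve (3.5) on $I_0$ with $\Omega=M\omega$ and $\|V(1)\|_X\le1$. By (3.6) and (3.9), the function $\chi(r/n)V$ solves the system with coefficient $\Omega_n$ up to an error $O(1/n)$ in $L^2_tL^2$. Also $\|(1-\chi(r/n))V(t)\|\le Ce^{-n/2}$. The $L^2$ energy estimate, which is independent of $\Omega_n$, gives the first limit.

For the second limit, let $(f_n,G_n)$ solve the system with coefficient $\Omega_n$ on $J=(t_M,\Lambda^2)$, with arbitrary data in the unit ball of $X$. By (3.6), these solutions are bounded in $L^\infty(J;X)\cap L^2(J;H^1)$. In particular, $h_n=iMw\operatorname{div}G_n$ is bounded in $L^2(J;L^2)$.

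The functions $N_n(y,y',t)=f_n(y,t)\overline{f_n(y',t)}$ are bounded in $L^2(\mathbb R^8\times J)$ and satisfy

$$
i\big(\Omega_n(y,t)-\Omega_n(y',t)\big)N_n=(\Delta_y+\Delta_{y'}-\partial_t)N_n+h_n(y)\overline{f_n(y')}+f_n(y)\overline{h_n(y')}.
$$

The right side is bounded in the sense of distributions. Divide by $n$ and use (3.9). Every weak limit $N$ then satisfies
$$(\omega(y,t)-\omega(y',t))N=0.$$
Since $\omega(\cdot,t)$ is analytic and nonconstant, $N=0$ almost everywhere. Testing against $\overline{\varphi(y)}\varphi(y')$ gives

$$\int_J|\langle f_n(t),\varphi\rangle|^2\,dt\to0\qquad\text{for every }\varphi\in L^2.$$

The sequence $f_n$ is bounded in $L^2(J;X\cap H^1)$, and $X\cap H^1$ embeds compactly in $L^2$. Expanding in an orthonormal basis, we conclude that $f_n\to0$ strongly in $L^2(J;L^2)$.

Now average the inequality
$$\|f_n(\Lambda^2)\|^2\le\|f_n(t)\|^2+2\int_J\|f_n\|\|h_n\|$$
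over $t\in J$. This gives $f_n(\Lambda^2)\to0$ in $L^2$. Finally, $G_n$ solves the heat equation with source $-iM(\nabla(wf_n)-2f_n\nabla w)$, which tends to $0$ in $L^2(J;H^{-1})$. The second limit follows. ∎

By Lemma 6, (3.6) and (A),
$$\mathcal RU_{M,\Omega_n}(\Lambda^2,1)\to\mathcal K_{\lambda,M}$$
in operator norm on $X$. By (B), for large $n$ this operator has an eigenvalue of modulus greater than $R$. Proposition 4 is proved. ∎

## 4. An unstable background in three dimensions

**Proposition 7.** *There is an unstable background on $\mathbb R^3$.*

*Proof.* Let $\bar B^{\rm pl}$ be the planar background of Proposition 4, with a Floquet eigenvalue $\mu$ satisfying $|\mu|>\Lambda$. Write $x=(x',z)$. Let $\tilde q$ be the trigonometric polynomial with $\tilde q'+2\tilde q=q$. For small $\varepsilon>0$, define

$$
\bar B_0^\varepsilon=\chi(\varepsilon z/r)\,p(\log r)\,e_\theta+\nabla\times\big(\chi(\varepsilon z/r)\,r\,\tilde q(\log r)\,e_\theta\big).\tag{4.1}
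$$

This field is axisymmetric, divergence free, smooth away from $0$, and invariant under $\mathcal R$. As $\varepsilon\to0$ it converges boundedly and almost everywhere to the planar datum. In Steps 1 and 2, constants are independent of $\varepsilon$.

**Step 1: an approximate solution.** We can write $\bar B_0^\varepsilon=(A^0+\varepsilon A^1)(x',\varepsilon z)$. The fields $A^j$ are independent of $\varepsilon$, invariant under $\mathcal R$, and smooth away from $0$. Moreover $A^0$ has no $e_r$ component. Correspondingly, write
$$H=e^{t\Delta}\bar B_0^\varepsilon=H^0+\varepsilon H^1,$$
where $H^0$ has no $e_r$ component. With $\varrho=1+r+\varepsilon|z|$, we have for $t\in I$

$$
|\nabla^kH^j|\le C_k\varrho^{-k},\qquad|\nabla^k\partial_zH^j|\le C_k\,\varepsilon\,\varrho^{-k-1}.\tag{4.2}
$$

To see this, split $A^j$ with a cutoff near the origin. The outer part satisfies (4.2), and Gaussian convolution preserves these bounds. The inner part is bounded and supported where $\varrho\le C$. Its $z$-derivative is bounded by $C\varepsilon/r$, which is locally integrable. For this part, put the remaining derivatives on the heat kernel.

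For fixed $z$, the field $H^0$ is a rotationally symmetric planar field, so its planar Hall term vanishes. Every remaining term of $Q(H,H)$ contains $\partial_z$ or a factor $\varepsilon$. Hence

$$
|\nabla^kQ(H,H)|\le C_k\varepsilon\varrho^{-2},\qquad\|Q(H,H)\|_{L^\infty(I;H^k)}\le C_k\varepsilon^{1/2}.\tag{4.3}
$$

**Step 2: axisymmetric perturbations are stable.** Let $W$ be real, axisymmetric and divergence free. Integration by parts gives
$$\langle Q(H,W),W\rangle=\int\big(W\cdot\nabla(\nabla\times H)\big)\cdot W.$$
By (4.2) and scaling, the symmetric part of $\nabla(\nabla\times H)$ has only $r\theta$ and $rz$ components, up to an error $O(\varepsilon/t)$. Those components are $O((r+\sqrt t)^{-2})$. Also

$$\frac{W_r}{r}=-\int_0^1(\partial_zW_3)(ar,z)\,a\,da,\qquad\text{so}\qquad\|W_r/r\|\le\|\partial_zW\|.$$

Thus, for all $t>0$,

$$
|\langle Q(H,W),W\rangle|\le C_1t^{-1/2}\|\partial_zW\|\|W\|+C\varepsilon t^{-1}\|W\|^2.\tag{4.4}
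$$

Fix an integer $N$, and let $\partial_tW=L_HW$ on $[1,\Lambda^{2N}]$. Choose a finite partition $\sum_jm_j(k)^2=1$ by smooth real even functions, as follows. The first is supported in $|k|\le\Lambda^{-N}$. The last is supported in $|k|\ge2C_1$ and equals 1 near infinity. Each of the others is supported in a set $k_j\le|k|\le4k_j$.

The fields $W_j=m_j(D_z)W$ are axisymmetric and divergence free. By (4.2), the commutators of $m_j(D_z)$ with $H$ and with $\nabla\times H$ have norm at most $C_N\varepsilon$ on $L^2$. Hence
$$\partial_tW_j-L_HW_j=\nabla\times E_j,\qquad\|E_j\|_{L^2_tL^2}\le C_N\varepsilon\|W(1)\|.$$
By (4.4),

$$\frac d{dt}\|W_j\|^2\le(\gamma_j(t)+C\varepsilon)\|W_j\|^2+\|E_j\|^2.$$

Here $\gamma_j=2C_1\Lambda^{-N}t^{-1/2}$ for the first piece, $\gamma_j=0$ for the last, and $\gamma_j=(8C_1k_jt^{-1/2}-k_j^2)_+$ for the others. In every case
$$\int_1^{\Lambda^{2N}}\gamma_j\,dt\le4C_1+64C_1^2.$$
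Summing over $j$, we get $\|W(\Lambda^{2N})\|\le C_*\|W(1)\|$ for $\varepsilon\le\varepsilon_N$, with $C_*$ independent of $N$.

Let $\mathcal F_H$ be the Floquet operator of $H$ restricted to axisymmetric fields. We have shown that $\|\mathcal F_H^N\|\le C_*\Lambda^{-3N/2}$. Fix $N$ so that this is at most $\frac12$. Then $(1-\mathcal F_H)^{-1}$ is bounded uniformly for small $\varepsilon$.

**Step 3: an exact solution.** Let $F$ be axisymmetric and divergence free, with $\Lambda^2F(\Lambda x,\Lambda^2t)=F(x,t)$. By Step 2, the equation $\partial_tZ-L_HZ=F$ has a unique axisymmetric DSS solution with values in $L^2$. Smoothing from the preceding period gives
$$\|Z\|_{3,I}\le C\|F\|_{L^2(I;H^2)},$$
uniformly in $\varepsilon$. By (2.3), (4.3) and the contraction principle, there is a DSS solution of

$$\partial_tZ-L_HZ=-Q(H,H)-Q(Z,Z),\qquad\|Z\|_{3,I}\le C\varepsilon^{1/2}.$$

By higher regularity, $Z\in L^\infty(I;H^k)$ for all $k$. The field $\bar B^\varepsilon=H+Z$ solves (1.2).

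To check decay, write
$$\partial_tZ-L^0_{\bar B^\varepsilon}Z=-Q(H,H)-Q(H,Z).$$
For fixed $\varepsilon$, the right side multiplied by $\langle x\rangle^{1/4}$ lies in $L^2(I;L^2)$. Apply (2.2) with $\rho=\min(\langle\kappa x\rangle,n)^{1/4}$ and $\kappa$ small. Since $Z$ is DSS and $\rho$ is radially nondecreasing,

$$\Lambda^{3/2}\|\rho Z(1)\|\le\|\rho Z(\Lambda^2)\|\le\sup_I\|\rho Z\|\le2\|\rho Z(1)\|+C_\varepsilon .$$

Letting $n\to\infty$ gives $\langle x\rangle^{1/4}Z\in L^\infty(I;L^2)$. Integration by parts gives
$$\|\langle x\rangle^{1/8}\nabla^kZ\|^2\le C_k\|\langle x\rangle^{1/4}Z\|\,\|Z\|_{H^{2k}}.$$
So $\bar B^\varepsilon$ is a background.

**Step 4: instability.** Let $\mathcal F_\varepsilon$ and $\mathcal F_0$ be the Floquet operators of $\bar B^\varepsilon$ and of the $z$-independent field $\bar B^{\rm pl}$. We let them act on all divergence-free fields in $X(\mathbb R^3)$. They are compact by (A).

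The map $\Gamma W=\int W\,dz$ has dense range in the divergence-free fields of $L^2(\mathbb R^2)$, because its range contains the curl of every planar test field. If $\mathcal F^{\rm pl}$ is the planar Floquet operator, then
$$\Gamma\mathcal F_0=\Lambda^{-1}\mathcal F^{\rm pl}\Gamma.$$
By Lemma 3 and (C), $\mu/\Lambda$ is an eigenvalue of $\mathcal F_0$.

The fields $\bar B^\varepsilon$ are uniformly bounded in $L^\infty(I;W^{1,\infty})$. They converge to $\bar B^{\rm pl}$ locally uniformly, together with their gradients. Therefore

$$\eta_\varepsilon:=\sup_{\mathbb R^3\times I}e^{-|x|}\big(|\bar B^\varepsilon-\bar B^{\rm pl}|+|\nabla(\bar B^\varepsilon-\bar B^{\rm pl})|\big)\to0.$$

The difference of the two linearized solutions with the same data $W(1)$ has a source $\nabla\times E$ with $\|E\|_{L^2(I;L^2)}\le C\eta_\varepsilon\|W(1)\|_X$. By (2.1) and (A), $\mathcal F_\varepsilon\to\mathcal F_0$ in operator norm. Since $|\mu/\Lambda|>1$, fact (B) shows that $\bar B^\varepsilon$ is unstable for small $\varepsilon$. ∎

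## 5. From instability to non-uniqueness

**Proposition 8.** *Let $\bar B=e^{t\Delta}\bar B_0+Z$ be an unstable background on $\mathbb R^d$. Let $u_0\in\bigcap_kH^k$ and $B_0$ be divergence free. Suppose that $B_0$ is compactly supported, and that $B_0-\bar B_0$ is smooth on $\mathbb R^d$ and vanishes at $0$. Then, for some $T>0$, there are pairwise distinct solutions $(u_a,B_a)$, $a\in[-1,1]$, of (1.1) with these data, all regular on $[0,T]$.*

*Proof.* Put

$$D=e^{t\Delta}(B_0-\bar B_0),\qquad\tilde B=\bar B+D=e^{t\Delta}B_0+Z,\qquad\tilde u=e^{\nu t\Delta}u_0.$$

Let $\mu$ be an unstable eigenvalue. By Lemma 3, we can choose $0<\sigma<\delta$ so that $\Lambda^\sigma<|\mu|$ and $\mathcal F$ has no spectrum on the circle of radius $\Lambda^\sigma$.

Take $T=\Lambda^{-2n_0}$ with $n_0$ large. All constants in Steps 1–3 are independent of $T$. Let $\ell$ range over the integer powers of $\Lambda$ with $\ell^2I\subset(0,T]$, and write $W^\ell(x,t)=W(\ell x,\ell^2t)$ for $t\in I$. Define Banach spaces of real divergence-free fields on $(0,T]$ by

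$$
\|W\|_{\mathcal X}=\sup_\ell\ell^{-\sigma}\|W^\ell\|_{3,I},\qquad\|F\|_{\mathcal Y}=\sup_\ell\ell^{2-\sigma}\|F^\ell\|_{L^2(I;H^2)}.
$$

The assumptions on $B_0$ imply, for all $k\ge0$,

$$
|\nabla^kD^\ell|\le C_k\langle x\rangle^{-k}\min(1,\ell\langle x\rangle)\le C_k\,\ell^\delta\langle x\rangle^{\delta-k}.\tag{5.1}
$$

**Step 1: the operator $\partial_t-L_{\bar B}$ has a uniformly bounded right inverse $\mathcal Y\to\mathcal X$ and a nontrivial kernel in $\mathcal X$.**

Extend $F\in\mathcal Y$ by zero for $t>T$. In terms of $W_n=W(\Lambda^n\cdot,\Lambda^{2n})$, $n\in\mathbb Z$, the equation $\partial_tW-L_{\bar B}W=F$ becomes

$$W_{n+1}=\mathcal FW_n+F_n,\qquad\|F_n\|\le C\Lambda^{\sigma n}\|F\|_{\mathcal Y}.$$

Let $\Pi_-$ and $\Pi_+$ be the spectral projections inside and outside the chosen circle. They preserve real fields. The formula

$$W_n=\sum_{j<n}\mathcal F^{n-1-j}\Pi_-F_j-\sum_{j\ge n}\mathcal F^{n-1-j}\Pi_+F_j$$

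gives a solution with $\|W_n\|\le C\Lambda^{\sigma n}\|F\|_{\mathcal Y}$. Smoothing gives the bound in $\mathcal X$.

An eigenfunction for $\mu$ generates a solution of the homogeneous equation on $(0,\infty)$ with $W(\Lambda x,\Lambda^2t)=\mu W(x,t)$. Since $|\mu|>\Lambda^\sigma$, its real and imaginary parts lie in $\mathcal X$. At least one of them is nonzero.

**Step 2: for small $T$, the same is true of $\partial_t-L_{\tilde B}$.**

The coefficient $D$ is not uniformly small, so we first invert the principal parts. Let $S$ and $\bar S$ be the solution operators, with zero data at $t=0$, of $\partial_t-L^0_{\tilde B}$ and $\partial_t-L^0_{\bar B}$. Both flows are $L^2$ contractions, and
$$\int_0^t\|F\|\le Ct^{d/4+\sigma/2}\|F\|_{\mathcal Y}.$$
By smoothing, $S,\bar S:\mathcal Y\to\mathcal X$ are uniformly bounded. They give the unique solutions in $\mathcal X$.

Let $\|F\|_{\mathcal Y}\le1$ and $V=(S-\bar S)F$. Then
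$$\partial_tV-L^0_{\tilde B}V=-Q(\bar SF,D).$$
Apply (2.2) to $V^\ell$, with $\rho=\langle\kappa x\rangle^{-\delta}$ and $\kappa$ small and fixed. By (5.1),

$$\sup_I\|\rho V^\ell\|\le2\|\rho V^\ell(1)\|+C\ell^{\sigma+\delta}.$$

A change of variables gives
$$\|\rho V^{\Lambda\ell}(1)\|\le\Lambda^{\delta-d/2}\|\rho V^\ell(\Lambda^2)\|.$$
Since $2\Lambda^{\delta-d/2}<1$, iterating from arbitrarily small scales yields $\sup_I\|\rho V^\ell\|\le C\ell^{\sigma+\delta}$. Interpolation with $\|\rho V^\ell\|_{L^2(I;H^4)}\le C\ell^\sigma$ gives
$$\|\rho V^\ell\|_{L^2(I;H^3)}\le C\ell^{\sigma+\delta/4}.$$
By (2.4), it follows that $\|Q(\bar B,V)\|_{\mathcal Y}\le CT^{\delta/8}$. Moreover, (5.1) gives $\|Q(D,SF)\|_{\mathcal Y}\le CT^{1/2}$.

Consequently the two operators on $\mathcal Y$,

$$\mathcal T=(\partial_t-L_{\tilde B})S=1+Q(\tilde B,S\,\cdot),\qquad\bar{\mathcal T}=(\partial_t-L_{\bar B})\bar S=1+Q(\bar B,\bar S\,\cdot),$$

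satisfy $\|\mathcal T-\bar{\mathcal T}\|\to0$ as $T\to0$.

If $W\in\mathcal X$ solves $\partial_tW-L_{\bar B}W=F$, then $W=\bar S(F-Q(\bar B,W))$. So Step 1 provides a uniformly bounded right inverse $\bar{\mathcal J}$ of $\bar{\mathcal T}$, and a unit vector $F_*$ in its kernel. For small $T$,
$$\mathcal J=\bar{\mathcal J}(\mathcal T\bar{\mathcal J})^{-1}$$
is a uniformly bounded right inverse of $\mathcal T$, and $F_*-\mathcal J\mathcal TF_*$ is a nonzero element of its kernel.

Applying the injective map $S$, we obtain a uniformly bounded right inverse $\mathcal G=S\mathcal J$ of $\partial_t-L_{\tilde B}$. We also obtain a kernel element $W_*$, which we normalize by $\|W_*\|_{\mathcal X}=1$.

**Step 3: the nonlinear problem.** For $u=\tilde u+v$ and $B=\tilde B+W$, system (1.1) reads

$$
\begin{aligned}
(\partial_t-\nu\Delta)v&=\mathcal N_1:=\mathbb P(B\cdot\nabla B-u\cdot\nabla u),\\
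(\partial_t-L_{\tilde B})W&=\mathcal N_2:=Q(\bar B,\bar B)-Q(\tilde B,\tilde B)-Q(W,W)+\nabla\times(u\times B).
\end{aligned}
$$

We first estimate $\mathcal N=(\mathcal N_1,\mathcal N_2)$ at $(v,W)=0$. After rescaling, the Hall residual is
$$-Q(\bar B,D^\ell)-Q(D^\ell,\bar B)-Q(D^\ell,D^\ell).$$
By (2.4) and (5.1), its terms without $Z$, and their derivatives, are $O(\ell^\delta\langle x\rangle^{\delta-2})$. This is $O(\ell^\delta)$ in $L^2$, because $d\le3$ and $\delta<\frac12$. The terms containing $Z$ are $O(\ell^\delta)$ in $H^2$, by the weighted bounds on $Z$.

After rescaling, every other term has the form $\ell\,U\cdot\nabla U'$ with $U,U'\in\{\tilde u^\ell,\tilde B^\ell\}$, possibly followed by $\mathbb P$. These fields are uniformly bounded in $W^{3,\infty}$. Decomposing $B_0$ over dyadic annuli shows that $B_0\in H^s$ for all $s<d/2$. Taking $s=\frac34$ gives $\|\nabla U'\|_{H^2}\le C\ell^{-3/4}$. So these terms are $O(\ell^{1/4})$ in $H^2$. Altogether,

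$$\|\mathcal N(0)\|_{\mathcal Y^2}\le CT^{(\delta-\sigma)/2}.$$

The terms of $\mathcal N$ that are linear in $(v,W)$ are of first order, and gain a factor $\ell$ on rescaling. Together with (2.3), this shows that $\mathcal N$ has Lipschitz constant at most $CT^{\sigma/2}$ on the ball of radius 2 in $\mathcal X^2$.

Let $S_\nu:\mathcal Y\to\mathcal X$ be the solution operator of $\partial_t-\nu\Delta$ with zero data. It is bounded for the same reason as $S$. For small $T$ and $|a|\le1$, the contraction principle gives a unique solution in that ball of

$$
(v,W)=(0,aW_*)+\big(S_\nu\mathcal N_1(v,W),\ \mathcal G\mathcal N_2(v,W)\big).\tag{5.2}
$$

It depends Lipschitz continuously on $a$. Different values of $a$ give different solutions, because (5.2) recovers $aW_*$ from $(v,W)$.

**Step 4: regularity and the initial data.** By scaling, the triple $V=(v,W,Z)$ satisfies

$$\|V(t)\|_{\dot H^s}\le Ct^{(d/2-s)/2}\quad(0\le s\le3),$$
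$$\|V(t)\|_{L^\infty}\le C,\qquad\|\nabla V(t)\|_{L^m}\le Ct^{-\frac12(1-d/m)}\quad(2\le m\le\infty).$$

Also $|\nabla e^{t\Delta}B_0|\le C(|x|+\sqrt t)^{-1}$. Thus the data are attained in $H^s$ for every $s<d/2$, and property 3 holds. Higher regularity gives the rest of property 1.

The energy equality holds for $t_0>0$ by smoothness. It extends to $t_0=0$ by strong continuity in $L^2$ and monotone convergence. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** Apply Proposition 8 to the background of Proposition 4 with $R=1$, and to the data in the theorem. Here $\tilde u=0$, and $\tilde B=e^{t\Delta}B_0$ is rotationally symmetric. Hence $Q(\tilde B,\tilde B)=0$, and $\tilde B\cdot\nabla\tilde B=-r^{-1}\tilde B_\theta^2e_r$ is a gradient. So $\mathcal N(0)=0$, and the parameter $a=0$ gives the solution $(0,\tilde B)$.

It follows that $V=(u_a,B_a-\tilde B)$ satisfies $\|V(T)\|_{H^3}\le C_T|a|$. Continue the solution past $T$ by the local $H^3$ theory. As long as it exists,

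$$
\frac d{dt}\|V\|_{H^3}^2+c\|\nabla V\|_{H^3}^2\le C\|\tilde B\|_{W^{4,\infty}}^2\|V\|_{H^3}^2+C\|V\|_{H^3}\|\nabla V\|_{H^3}^2 .
$$

Indeed, the terms containing $\tilde B$ are in divergence form. After the Hall cancellation they are bounded by $C\|\tilde B\|_{W^{4,\infty}}\|V\|_{H^3}\|\nabla V\|_{H^3}$. The cubic terms cancel at order zero. At orders one to three, the product inequality bounds them by the last term.

Since $B_0\in L^1(\mathbb R^2)$, we have $\|\tilde B(t)\|_{W^{4,\infty}}\le C_T/t$ for $t\ge T$, which is square integrable. For small $|a|$, Grönwall's inequality and a continuity argument give
$$\sup_{t\ge T}\|V(t)\|_{H^3}\le C_T|a|.$$
These solutions are therefore global and smooth for all $t>0$. ∎

**Proof of Theorem 2.** Take the unstable background of Proposition 4 or 7. There is a compactly supported divergence-free field $B^\sharp$, smooth away from $0$, that equals $\bar B_0$ near $0$. For $d=2$, take $\chi(r)\bar B_0$. For $d=3$, insert the factor $\chi(|x|)$ next to each $\chi(\varepsilon z/r)$ in (4.1).

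Smooth, compactly supported divergence-free fields are dense among the divergence-free fields of $H^s$. Let $B'$ be one of them, and set

$$B_0=B'+(B^\sharp-B')(\Lambda^n\,\cdot).$$

Then $B_0-\bar B_0$ is smooth and vanishes at $0$, and $|\nabla^kB_0|\le C_k|x|^{-k}$. Moreover,

$$\|B_0-B'\|_{H^s}\le C\Lambda^{n(s-d/2)}\to0\qquad(n\to\infty).$$

Proposition 8 gives a continuum of distinct regular solutions on some interval $[0,T]$. Continue each from time $T$ by a global Leray–Hopf solution, which exists for any divergence-free $L^2$ data [CDL, CW]. ∎
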